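\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}

\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\K}{\mathcal K}
\newcommand{\ov}{\overline}

\begin{document}
\title{Finitely Many Forbidden Induced Subgraphs,\\ Well-Quasi-Ordering and Clique-Width}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider hereditary classes of graphs that are well-quasi-ordered (wqo) by the induced subgraph relation. Confirming a conjecture of Lozin, Razgon and Zamaraev, we prove that every such class defined by finitely many forbidden induced subgraphs has bounded clique-width. We also show that it is decidable whether a class given by finitely many forbidden induced subgraphs is labelled wqo.
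\end{abstract}

\section{Introduction}
A quasi-order is a {\it well-quasi-order} if every infinite sequence $x_1,x_2,\ldots$ has two terms $x_i\le x_j$ with $i<j$. For finite graphs under the induced subgraph relation, this means that there is no infinite antichain. A class of graphs is {\it hereditary} if it is closed under taking induced subgraphs. It is {\it finitely defined} if it consists of the graphs that avoid a finite list of induced subgraphs. It is {\it labelled wqo} if it remains wqo when the vertices carry labels from any fixed well-quasi-order and embeddings must send every label to one at least as large.

Which finitely defined classes are wqo has mostly been studied one list at a time. Damaschke \cite{Dam} settled the case of a single forbidden graph. Ding \cite{Ding} and Korpelainen and Lozin \cite{KL} treated bipartite graphs without long induced paths. In particular, $P_6$-free bipartite graphs are wqo and $P_7$-free bipartite graphs are not \cite{KL}. All the wqo classes found in these papers have bounded clique-width, and Daligault, Rao and Thomass\'e \cite{DRT} asked whether this holds for every hereditary wqo class. Lozin, Razgon and Zamaraev \cite{LRZ} constructed a counterexample. It has infinitely many minimal forbidden induced subgraphs, and they conjectured that every {\it finitely defined} wqo class has bounded clique-width.

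The conjecture is known for classes without large bicliques \cite{ALR} and has been verified for many pairs of forbidden graphs \cite{DLP1,DLP2}. The strongest general result is the recent theorem of Duron, M\"ahlmann and Toru\'nczyk \cite{DMT}: a hereditary class that remains wqo with two incomparable labels has bounded clique-width. Such classes are finitely defined \cite{Pou,DRT}. However, a finitely defined wqo class need not remain wqo with two labels \cite{BEV}, so their theorem leaves the conjecture open.

In the present paper we prove the conjecture (Theorem~\ref{thm:main}). We also prove that labelled well-quasi-orderability is decidable for finitely defined classes (Theorem~\ref{thm:dec}). Dumas and Lopez \cite{DL} had obtained this for classes of bounded clique-width. We do not settle the decidability of unlabelled well-quasi-orderability.

Both results rest on path-like configurations that we call chains. Section~\ref{sec:tools} develops the tools. Section~\ref{sec:core} shows that a finitely defined class of unbounded clique-width contains arbitrarily long chains with a bounded number of colours. Here the finite list allows us to cut graphs of the class and glue the pieces periodically, provided that no small induced subgraph is new. Section~\ref{sec:wqo} shows that in a finitely defined wqo class long chains cannot be responsible for large clique-width.

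We use one lemma of \cite{DMT} as a starting point, and several ideas have other sources. Chains are relatives of the letter graphs of Petkov\v sek \cite{Pet}, of the chains in \cite{CKOS} and of the example in \cite{BEV}. Our use of ultrafilters is the coheir construction of model theory (compare \cite{BL}). The proof of Lemma~\ref{lem:rich} adapts the path-growing argument of Gy\'arf\'as \cite{Gya}.

All graphs are simple and undirected. An infinite graph is said to be in a hereditary class if all its finite induced subgraphs are. We write $e(u,v)=1$ if $u$ and $v$ are adjacent and $e(u,v)=0$ otherwise. A pair of vertex sets $A,B$ is {\it homogeneous} if $e$ is constant on the pairs of distinct vertices in $A\times B$. A vertex {\it splits} a set if it has a neighbour and a non-neighbour, other than itself, in that set.

The {\it cut-rank} of $L\subseteq V(G)$ is the rank over $\mathbb F_2$ of the adjacency matrix between $L$ and its complement. A set $W$ is {\it well-linked} if every $L$ has cut-rank at least $\min(|W\cap L|,|W\setminus L|)$. The only fact about clique-width needed for the conjecture is due to Oum and Seymour \cite{OS}: a class has bounded clique-width if and only if it has bounded rank-width, if and only if its well-linked sets have bounded size.

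\section{Chains, patterns and ultrafilters}\label{sec:tools}

\subsection{Chains and patterns}

\begin{dfn}
An {\it $m$-chain} is a sequence of distinct vertices $x_1,\ldots,x_n$ for which there are colours $c_1,\ldots,c_n\in[m]$ and a function $\Delta:[m]^2\to\{0,1\}$ such that, for $i<j$,
$$e(x_i,x_j)\ne\Delta(c_i,c_j)\quad\Longleftrightarrow\quad j=i+1.$$
A hereditary class is {\it chain-free} if for every $m$ the $m$-chains in its graphs have bounded length.
\end{dfn}

Suppose that we are given $m$ functions $V(G)\to\{0,1\}$, called {\it predictions}, and that each vertex $u$ is assigned one of them, $f_u$. Draw an {\it arc} $u\to v$ if $u\ne v$ and $e(u,v)\ne f_u(v)$. A shortest directed path between two vertices is an $m2^m$-chain: colour $u$ by $f_u$ and by the values of all predictions at $u$. So in a chain-free class the length of shortest directed paths is bounded by a number $d(m)$. This remains true if a vertex may have several predictions and receives the arcs of all of them, because a path uses only one prediction at each vertex.

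We say that $u$ is {\it correct on} a set $F$ if $u\notin F$ and $u$ has no arc to $F$. A set or a path is correct on $F$ if all its vertices are.

\begin{lem}\label{lem:conv}
Let $G$ be in a chain-free class, and fix finitely many predictions. Let $W_1,W_2,\ldots$ be non-empty finite vertex sets. For each $j$ and each $u\in W_{j+1}$ let a directed path from $u$ to $W_j$ be given, each path with its own assignment of predictions. Then there is a finite set $F$ on which infinitely many of these paths are not correct.
\end{lem}

\begin{proof}
Suppose not, and give each vertex all the predictions it has on these paths. The union of the paths is infinite, and each of its vertices has finitely many in-neighbours in it and reaches $W_1$. Hence the distances to $W_1$ are finite but unbounded, a contradiction.
\end{proof}

\begin{dfn}
A {\it pattern} consists of distinct vertices $x_{i,s}$, where $i\in[n]$ and $s$ ranges over a linearly ordered set. Fixing $i$ gives a {\it layer} and fixing $s$ gives a {\it strand}. Distinct non-consecutive layers form homogeneous pairs. For each $i<n$, the value $e(x_{i,s},x_{i+1,t})$ is a non-constant function of which of $s<t$, $s=t$, $s>t$ holds. The {\it size} of a pattern is the smaller of the numbers of layers and strands.
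\end{dfn}

This includes the patterns of Brignall and Cocks \cite{BC} used in \cite{DMT}, so the Separator Lemma of \cite{DMT} gives the following.

\begin{thm}[Duron, M\"ahlmann and Toru\'nczyk \cite{DMT}]\label{thm:sep}
If the patterns in a class have bounded size, then there are a number $b$ and a function $f$ with the following property. For every graph $H$ in the class and every set $W$ of at least $f(n)$ vertices, $V(H)$ has a partition $P_1,\ldots,P_n$ such that each part meets $W$ and, for each $i$, the adjacency matrix between $P_{<i}$ and $P_{>i}$ has rank at most $b$ over $\mathbb F_2$.
\end{thm}

\begin{lem}\label{lem:pat}
A chain-free class of unbounded clique-width contains arbitrarily large patterns.
\end{lem}

\begin{proof}
Otherwise apply Theorem~\ref{thm:sep} to a huge well-linked set. Let $d=d(2^b)$. By Ramsey's theorem there are $m\le 2^b$ and indices $2^b<t_1<\dots<t_{d+2}<n-2^b$ such that, for all $i<j$, the vertices of $P_{\le t_i}$ have exactly $m$ neighbourhoods in $P_{>t_j}$. Choose $m$ vertices of $P_{\le t_1}$ with distinct neighbourhoods in $P_{>t_{d+2}}$, and use their adjacency functions as predictions. For $i\le d+1$, every vertex of $P_{\le t_i}$ agrees with one of them on $P_{>t_{i+1}}$. So the predictions can be assigned in such a way that all arcs from $P_{\le t_i}$ end in $P_{\le t_{i+1}}$. The set of vertices reachable from $P_{\le t_1}$ is then contained in $P_{\le t_{d+1}}$. No arc leaves it, so its cut-rank is at most $m$. This contradicts well-linkedness.
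\end{proof}

\subsection{Links between ultrafilters}

{\it Until the end of Section~\ref{sec:core}, $\X$ is a chain-free class defined by forbidden induced subgraphs with at most $k$ vertices, where $k\ge4$, and $G$ is a countably infinite graph in $\X$.}

A {\it point} is a non-principal ultrafilter on $V(G)$. The points form a compact space whose clopen sets are the sets $\ov A=\{p: A\in p\}$. The {\it trace} of $p$ is the function $\tau_p$ such that $\tau_p(v)=e(u,v)$ for $p$-almost all $u$. Let $M(p,q)$ be the value of $\tau_p(v)$ for $q$-almost all $v$.

Two points $p,q$, possibly equal, are {\it linked} if there is no homogeneous pair $A\in p$, $B\in q$. If they are not linked, then the value of $e$ on such a pair is $M(p,q)=M(q,p)$. Walks, induced paths, geodesics, distances and balls $B_r(\cdot)$ of points refer to the graph of links.

Being linked is a closed relation, so a termwise limit of walks is a walk. We use two consequences of this, both also valid inside a closed set of points. First, balls around closed sets are closed. Second, given $p$, $n$ and a finite clopen partition, every walk of length at most $n$ that starts close enough to $p$ has a {\it shadow}: a walk that starts at $p$ and passes through the same sequence of parts.

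A graph on $[n]$ is {\it realizable along} $p_1,\ldots,p_n$ if, for all $A_i\in p_i$, it is induced by some distinct vertices $x_i\in A_i$. The sequence $p_1,\ldots,p_n$ is a {\it run} if the chain with colours $p_1,\ldots,p_n$ and $\Delta=M$ is realizable along it.

\begin{lem}\label{lem:real}
\begin{enumerate}
\item Along an induced path one can realize every graph that agrees with $M$ on non-consecutive pairs. In particular, induced paths are runs.
\item Finitely many realizable graphs, listed in any order, can be realized disjointly in prescribed sets so that $e(x,y)=M(p,q)$ whenever $x$ represents $p$ in an earlier graph and $y$ represents $q$ in a later one.
\item Let $p_1,\ldots,p_n$ be a walk, let $A_i\in p_i$, and fix a prediction for each $i$. Then $p_1$-almost every vertex starts, and $p_n$-almost every vertex ends, a directed walk through $A_1,\ldots,A_n$. We call it a {\rm lift}.
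\end{enumerate}
\end{lem}

\begin{proof}
If $p,q$ are linked and $B\in q$, then $p$-almost every vertex splits $B$, since otherwise we get a homogeneous pair. So along a walk we can shrink $A_{n-1},\ldots,A_1$ in turn until every vertex of $A_i$ splits $A_{i+1}$. For (1), first make the sets disjoint and the non-consecutive pairs homogeneous. For (3), first make each prediction constant on each set, and shrink in the opposite direction for the second assertion. For (2), shrink the sets so that the traces of all points involved are constant on them. Then realize the graphs from last to first, using vertices that agree with the traces of their points on all vertices already chosen.
\end{proof}

\begin{lem}\label{lem:per}
There is no infinite periodic sequence of points in which every $k$ consecutive terms form a run.
\end{lem}

\begin{proof}
Consider the infinite chain that has this sequence of colours and $\Delta=M$. Any $k$ of its vertices fall into maximal intervals. These are realizable, so Lemma~\ref{lem:real}(2) embeds the $k$ vertices in $G$. Thus the whole chain is in $\X$, and it has finitely many colours.
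\end{proof}

In particular, there is no induced cycle with more than $k$ points. The following consequence is standard (compare \cite{CD}).

\begin{lem}\label{lem:tree}
The following hold in every induced subgraph of the graph of links.
\begin{enumerate}
\item Two points at distance $t$ from $x$ that lie in the same component of the complement of $B_{t-1}(x)$ are at distance at most $k$.
\item Every point of a geodesic is within distance $k$ of every walk joining its ends.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), assume $t\ge2$ and take neighbours $z,z'$ of the two points at distance $t-1$ from $x$. If they are distinct and not linked, join them by a shortest path with interior outside $B_{t-1}(x)$ and by a shortest path with interior in $B_{t-2}(x)$. This gives an induced cycle, so $z,z'$ are at distance at most $k/2$. For (2), let the point be at distance $t$ from the first end $x$, and apply (1) to it and the last point of the walk at distance $t$ from $x$.
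\end{proof}

\begin{lem}\label{lem:anch}
For every point $p$ and every finite set of predictions there is a finite set $F$ for which no $A\in p$ has the following property: each $u\in A$ reaches each $v\in A$ by a directed path that is correct on $F$, for some assignment of these predictions.
\end{lem}

\begin{proof}
Otherwise take finite sets $F_1\subseteq F_2\subseteq\cdots$ exhausting $V(G)$ and corresponding sets $A_j\in p$. Apply Lemma~\ref{lem:conv} to one-element sets $W_j\subseteq A_j\cap A_{j+1}$.
\end{proof}

\begin{lem}\label{lem:fin}
The points of a ball $B_r(p)$ have finitely many traces.
\end{lem}

\begin{proof}
Let $r$ be the least radius for which this fails. There are $q_n\in B_r(p)$, vertices $g_n$ and a function $\tau$ such that $\tau_{q_n}\to\tau$ pointwise and $\tau_{q_n}(g_n)\ne\tau(g_n)$. The $g_n$ leave every finite set. Passing to a subsequence, we may assume that $e(g_n,\cdot)$ converges pointwise to a function $\gamma$, and that the value of $\gamma$ on $q_n$-almost all vertices does not depend on $n$. As predictions take the traces in $B_{r-1}(p)$, together with $\tau$ for vertices representing the $q_n$ and $\gamma$ for the $g_n$.

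Given a finite set $F$, take $n$ large and $n'$ much larger. Then $q_n$-almost every vertex has an arc to $g_n$. Since $\tau_{q_n}(g_n)\ne\tau_{q_{n'}}(g_n)$, there is $q\in\{q_n,q_{n'}\}$ such that $g_n$ has arcs to $q$-almost all vertices. Lift geodesics from $p$ to $q_n$ and from $q$ to $p$. We find that $p$-almost every vertex reaches $g_n$ and is reached from $g_n$ by paths correct on $F$. This contradicts Lemma~\ref{lem:anch}.
\end{proof}

\subsection{Charts}

\begin{dfn}
Let $S$ be a closed set of points with finitely many traces. A {\it chart} of $S$ is a vertex set $U$ with $S\subseteq\ov U$, partitioned into finitely many colour classes, together with a function $\Delta$ on pairs of colours. A point of $\ov U$ has the colour of the class it contains. We require that every colour $\alpha$ occurs in $S$, that all points of $S$ of colour $\alpha$ have the same trace, and that this trace equals $\Delta(\alpha,\beta)$ on the class $\beta$. This trace is the prediction of the vertices of colour $\alpha$.
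\end{dfn}

To obtain a chart, colour $q\in S$ by $\tau_q$ and by the values $M(p,q)$, $p\in S$. This is a finite clopen partition of $S$, and it suffices to take small enough disjoint vertex sets around its parts. We write $\Delta(u,v)$ for the value of $\Delta$ at the colours of $u$ and $v$, which may be vertices or points. On $S$ we have $\Delta=M$.

A chart can be shrunk, or restricted to a chart of a closed subset of $S$. Two charts of $S$ have the same arcs on a smaller chart, and all small enough charts are correct on a given finite set. Two unlinked points of $S$ contain sets with no arcs between them. Finally, shortest directed paths have bounded length, so if we choose such paths in arbitrarily small charts, {\it every termwise cluster point of them is a run in $S$}.

The strongly connected components of a chart $U$ are its {\it columns}. A point is {\it anchored in $U$} if it contains a column. Order the columns linearly so that no arc goes from an earlier column to a later one, and call the union of an initial interval of columns a {\it segment}. For $h,h'\in\ov U$ write $h\preceq h'$ if every segment in $h'$ is also in $h$. This is a total preorder, and we call $h,h'$ {\it equivalent} if $h\preceq h'\preceq h$. A point equivalent to an anchored point is anchored in the same column. We call $h,h'$ {\it joined in $U$} if they are connected by a walk in $\ov U$ or anchored in the same column.

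\begin{lem}\label{lem:chart}
Let $U$ be a chart of $S$ and let $h,h'\in\ov U$.
\begin{enumerate}
\item If $h,h'$ are linked, then they are equivalent.
\item If $h\preceq h'$ are unlinked and not both anchored, then $M(h,h')=\Delta(h,h')$.
\item On a set of equivalent unanchored points, either $M(h,h')=\Delta(h,h')$ for all pairs or $M(h,h')=\Delta(h',h)$ for all pairs.
\item If $h,h'$ are not joined, then, possibly after exchanging them, there are $A\in h$ and $A'\in h'$ with no directed path from $A$ to $A'$ in $U$.
\item A given point of $S$ is unanchored in every small enough chart.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Between a segment and its complement, adjacency is determined by the colours.

(2) Otherwise there are $A\in h$ and $A'\in h'$ with all arcs from $A$ to $A'$. Then no column meeting $A'$ is later than a column meeting $A$. Together with $h\preceq h'$, this forces both points to contain one column.

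(3) Let $J$ be the union of the segments that do not belong to these points. As $h$ is unanchored, $\tau_h(v)=\Delta(v,h)$ for $v\in J$ and $\tau_h(v)=\Delta(h,v)$ for $v\in U\setminus J$. The segment $J$ belongs to all the points or to none.

(4) Suppose that there are paths in both directions for all $A,A'$. A cluster point of shortest ones is a cyclic sequence of ultrafilters, possibly principal, through $h$ and $h'$. If all consecutive terms are linked, we have a walk. For each unlinked consecutive pair there are sets in the two terms with all arcs from the first set to the second, so lifts exist along the sequence as in Lemma~\ref{lem:real}(3). Fix one such pair of sets $B,B'$. For each of $h$ and $h'$, almost every vertex reaches $B$ and is reached from $B'$. So $h,h'$ are anchored in the same column.

(5) This follows from Lemma~\ref{lem:anch}.
\end{proof}

Two sets of points are {\it apart} if they are disjoint and no link joins them.

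\begin{lem}\label{lem:hair}
Let $\rho_1,\rho_2$ be runs, let $w_i$ be a block of $k$ consecutive terms of $\rho_i$, and let $\pi_i$ be a walk from the end of $\rho_i$ to the start of $\rho_{3-i}$. Then for some $i$ the block $w_i$ is not apart from $\rho_{3-i}\cup\pi_1\cup\pi_2$.
\end{lem}

\begin{proof}
Suppose both are. In a small chart of all the points involved, take a realization of $\rho_1$, followed by a lift of $\pi_1$, followed by a realization of $\rho_2$. This is possible because the first vertices of realizations of $\rho_2$ form a set in its first point. Discard what comes before $w_1$ and after $w_2$, and take a shortest directed path from the first remaining vertex to the last. It begins with the vertices representing $w_1$ and ends with those representing $w_2$. In the limit we obtain a run that begins with $w_1$ and ends with $w_2$. Symmetrically, there is a run from $w_2$ to $w_1$. Overlapping these runs alternately contradicts Lemma~\ref{lem:per}.
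\end{proof}

\section{Finitely defined chain-free classes have bounded clique-width}\label{sec:core}

Throughout this section we assume, for a contradiction, that $\X$ contains arbitrarily large patterns. We first find a closed set of points with long and highly recurrent geodesics. Then we show that these geodesics have few unanchored points. Finally, we use the columns in which their points are anchored to contradict Lemma~\ref{lem:conv}.

\subsection{A minimal set of points}

\begin{lem}\label{lem:rich}
We can choose $G$ and a set $Q_\infty\subseteq V(G)$ containing arbitrarily large patterns so that, for each $m$, there is a finite set in which the vertices of every large enough pattern in $Q_\infty$ have at least $m$ distinct neighbourhoods.
\end{lem}

\begin{proof}
Consider classes $\K$ of graphs from $\X$ with a fixed finite tuple $F$ of named vertices, closed under deleting unnamed vertices and having arbitrarily large patterns on unnamed vertices. The colour of an unnamed vertex is its neighbourhood in $F$. Call $\K$ {\it reduced} if every large enough pattern has all the colours that occur in $\K$. Any $\K$ becomes reduced when restricted to a minimal set of colours that supports arbitrarily large patterns. An {\it extension} of $\K$ is such a class with one more named vertex, whose deletion always gives a member of $\K$.

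We show that every reduced class has a reduced extension with more colours. The lemma follows by iterating this, taking a pattern of size $j$ from the $j$-th class, and passing to a limit graph.

Suppose that a reduced class $\K$ with $m$ colours has no such extension. Then:
\begin{quote}
$(*)$ For every $n$ there is $N$ such that, if $Q$ is a pattern of size at least $N$ with $F\cup Q$ in $\K$ and $F\cup Q\cup\{v\}$ in $\X$, then $Q$ contains a pattern of size $n$ none of whose colour classes is split by $v$.
\end{quote}
Indeed, otherwise the counterexamples generate an extension in which every large pattern has more than $m$ colours.

We prove by induction on $j$ that the following configuration exists in $\X$ for all large $n$. There is a pattern $Q$, with $F\cup Q$ in $\K$, that has $n$ monochromatic layers and strands indexed by $\mathbb Z$. There are further vertices $x_0,\ldots,x_j$, each with one of the $m$ colours, such that $x_0$ splits a colour class of $Q$ and $x_1,\ldots,x_j$ split none. Finally, $x_0\to\dots\to x_j$ is a directed path with no forward shortcuts, where the prediction of a vertex is the adjacency to its colour class in $Q$. For $j>d:=d(m)$ this is a contradiction. For $j=0$, compactness gives a long pattern with strands indexed by $\mathbb Z$, and we remove its last layer except for one vertex $x_0$.

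For the step, take a configuration with very many layers, and two vertices of $Q$ of the same colour that $x_0$ distinguishes. Apply $(*)$ to $x_0$ and a long interval of layers at distance at least $d+3$ from both vertices. We get a pattern $Q'$ with $n$ monochromatic layers and many strands, no colour class of which is split by $x_0$. Let $Q'_0$ consist of its two middle strands, and take the predictions from $Q'_0$. One of the two vertices, say $u$, has an arc to $x_0$.

Let $Q''$ be the union of the layers of $Q$ meeting $Q'_0$. Number the layers from $u\in L_0$ towards $Q''$, and let $L_s$ be the first that is not homogeneous to some colour class of $Q''$. The predictions are constant on each $L_i$ with $i<s$. Every vertex splits the neighbouring layers, so there is a directed path $u_s\to\dots\to u_0=u$ with $u_i\in L_i$.

If $L_{s+1}\not\subseteq Q''$, then $u_s$ distinguishes two layers of $Q''$ of the same colour, so it splits a colour class of $Q'_0$. Otherwise $s\ge d+2$, and there is a shortcut $u_b\to u_a$ with $a+2\le b<s$. Then all of $L_b$ has arcs to $u_a$, and consequently all of $L_{b+1},\ldots,L_s$ reaches $u$. Any vertex of $Q'_0\cap L_{s+1}$ is distinguished from any other vertex of $Q'_0$ by some vertex of $L_s$. So in both cases a vertex that splits a colour class of $Q'_0$ reaches $x_0$ through vertices of $Q$ that split none. Take a shortest such path. It has length at most $d$, and its vertices in $Q$ have no arcs to $x_1,\ldots,x_j$.

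Let the number of strands of $Q'$ tend to infinity, and pass to a limit graph in which they are indexed by $\mathbb Z$. Delete the strands that meet the path, and start the path at its last vertex that splits a colour class of what remains. This vertex precedes $x_0$. Append $x_1,\ldots,x_j$ and keep the first $j+2$ vertices. This completes the step.
\end{proof}

\begin{lem}\label{lem:Z}
For this $G$ there is a closed set $Z$ of points such that, in the graph of links induced on $Z$,
\begin{enumerate}
\item every non-empty open subset of $Z$ meets all long enough induced paths;
\item some point $o$ starts arbitrarily long geodesics.
\end{enumerate}
\end{lem}

\begin{proof}
By compactness and Zorn's lemma, there is a minimal closed $Z\subseteq\ov{Q_\infty}$ such that every $A$ with $Z\subseteq\ov A$ contains arbitrarily large patterns. An induced path with $n$ points in $\ov A$ gives a pattern of size $n$ in $A$: apply Lemma~\ref{lem:real}(2) to $n$ copies of this run. So (1) follows from minimality.

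For every $A\subseteq Q_\infty$ with $Z\subseteq\ov A$, every finite partition of $V(G)$ and every $n$, the pigeonhole principle gives a pattern of size $n$ in $A$ with each layer inside one part. Choose a vertex from each layer and take a cluster point of these sequences. It is an infinite walk in $Z$. It has infinitely many traces by Lemma~\ref{lem:rich}, so by Lemma~\ref{lem:fin} it lies in no ball.
\end{proof}

From now on, distances, balls and neighbourhoods are taken in $Z$. Two points at distance greater than $s$ have clopen neighbourhoods at distance greater than $s$. We can therefore fix the following, in this order.
\begin{itemize}
\item Non-empty clopen sets $Z_1,Z_2,Z_3$ at pairwise distance greater than $2k+6$.
\item A number $\kappa$ such that every induced path with $\kappa$ points has three subpaths with $k+3$ points, called {\it windows}, that start in $Z_1,Z_2,Z_3$ respectively and avoid the ends of the path. Put $r=\kappa+5k$.
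\item Non-empty clopen sets $Z_4,Z_5$ at distance greater than $10r$.
\item An even number $\ell\ge10r$ such that every geodesic of length $\ell/2$ meets $Z_5$. Put $R=2\ell$.
\end{itemize}

\subsection{Two restrictions on anchored and unanchored points}

The first lemma says that a walk anchored at two distant places cannot have the values of $M$ prescribed by the chart.

\begin{lem}\label{lem:tie}
Let $S$ be a ball, and let $S^1,S^2\subseteq S$ be closed sets at distance at least $k+2$. Let $U$ be a chart of $S$ and let $U^1,U^2\subseteq U$ be charts of $S^1,S^2$. If these charts are small enough, then no walk $w_0,\ldots,w_s$ in $\ov U$ with $s\le R$, with $w_0$ anchored in $U^1$ and with $w_s$ anchored in $U^2$ satisfies $M(w_i,w_j)=\Delta(w_i,w_j)$ for all $i,j$.
\end{lem}

\begin{proof}
Suppose that such walks exist for arbitrarily small charts. We may shorten them to induced paths. They have a cluster point $p_0,\ldots,p_s$, which is a walk from $S^1$ to $S^2$. Let $p_b$ be its first term within distance $1$ of $S^2$, and let $p_a$ be the last earlier term within distance $1$ of $S^1$. Then $b-a\ge k$.

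Take one of the paths close to this walk. By Lemma~\ref{lem:real}, realize the run $w_0,\ldots,w_s$ by $x_0,\ldots,x_s$ and, as a later graph, the reverse run by $y_s,\ldots,y_0$. We choose $x_s,y_s$ in the column of $U^2$ that belongs to $w_s$. Since $M=\Delta$ on the path, there is no arc from any $x_i$ to any $y_j$. Add a directed path from $x_s$ to $y_s$ in $U^2$, and take a shortest directed path from $x_0$ to $y_0$ in the union. For $i<b$ there are no arcs between $\{x_i,y_i\}$ and $U^2$. So this path begins with $x_0,\ldots,x_b$ and ends with $y_b,\ldots,y_0$. In the limit, after trimming, we get a run that begins with $p_a,\ldots,p_b$ and ends with $p_b,\ldots,p_a$.

The same argument for $w_b,\ldots,w_0$ and $U^1$ gives a run that begins with $p_b,\ldots,p_a$ and ends with $p_a,\ldots,p_b$. Overlapping the two runs alternately contradicts Lemma~\ref{lem:per}.
\end{proof}

The second lemma says that unanchored points are rare along geodesics. If they were frequent, we could cut a geodesic at these points and glue the pieces into a chain.

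\begin{lem}\label{lem:rare}
Let $z\in Z$ and let $U$ be a chart of $B_r(z)$. Every small enough clopen neighbourhood $O$ of $z$ satisfies $B_{r-1}(O)\subseteq\ov U$ and has the following property. On a geodesic with $L$ points, only $o(L)$ points lie within distance $2k$ of a point of $O$ that is unanchored in $U$.
\end{lem}

\begin{proof}
The closed sets $B_{r-1}(z)$ and $Z\setminus\ov U$ are apart, and $M$ is locally constant at unlinked pairs. So for small $O$ we have $B_{r-1}(O)\subseteq\ov U$, each $q\in Z\setminus\ov U$ is unlinked to each $h\in B_{r-1}(O)$, and $M(h,q)$ depends only on $q$ and the colour of $h$. We also require that walks of length less than $r$ from $O$ have shadows from $z$, with respect to the colours and to $Z_1,Z_2,Z_3$.

Suppose that the conclusion fails. Then there is a constant $C$ such that, for arbitrarily large $n$, some geodesic $P$ with at most $Cn$ points has $n$ pairwise apart subpaths with $\kappa$ points, each starting within distance $2k$ of an unanchored point of $O$. Call them {\it tubes}. We may assume that they have the same sequence of colours and windows in the same positions. The points of a tube are equivalent and unanchored. Order the tubes by $\preceq$, breaking ties arbitrarily. By Lemma~\ref{lem:chart}(2), $M=\Delta$ from an earlier tube to a later one. Also, for non-consecutive points of one tube, $\Delta$ is symmetric and equals $M$.

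Say that a colour $\gamma$ {\it cuts} a window if $\Delta(\gamma,\alpha)\ne\Delta(\alpha,\gamma)$ for the colour $\alpha$ of some interior point of the window. Any two points of $B_r(z)$ with such colours are linked. By considering a shadow of a tube, we see that each colour cuts at most one of the three windows. The points of a tube outside a window do not cut it. A {\it cutter} is a point of $P\cap\ov U$ outside the tubes whose colour cuts a window. By Lemma~\ref{lem:chart}(2), a cutter is equivalent to no tube, so it lies in one of the gaps of the order of tubes. The {\it weight} of a gap is the number of cutters in it.

\begin{claim}
There is $\delta>0$ such that, for every $t$, there are examples with $n$ arbitrarily large that have an interval $I$ of at least $\delta n$ tubes in which any $t$ internal gaps have total weight less than $|I|/4$.
\end{claim}

\begin{proof}
Pass to a sequence of examples in which, for each $i$, the $i$-th largest weight divided by $n$ converges to some $a_i$. As $\sum a_i\le C$, there is $b$ with $\sum_{i>b}a_i<1/8$. The $b$ heaviest gaps divide the tubes into at most $b+1$ intervals. Those with at least $n/(4b+4)$ tubes contain at least $3n/4$ tubes in total. If none of them is suitable, then at most $(b+1)t$ further gaps have total weight at least $3n/16$. This is impossible for large $n$.
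\end{proof}

{\it Connections.} From each tube of $I$, follow $P$ forward until it meets another tube of $I$ or a cutter in an internal gap of $I$. These stretches are disjoint, so at least $3|I|/4$ of them exist and have length bounded in terms of $C$ and $\delta$. By the claim, $t$ of those end at distinct tubes, or $t$ of them end at cutters in distinct gaps. A {\it connection} consists of the starting tube, the stretch, and either the final tube or the two tubes on either side of the gap of the final cutter. In the latter case one of these two tubes will later be chosen as final. Following $P$ backward gives a second list of connections.

Each connection touches boundedly many others, and $t$ is arbitrary. By Ramsey's theorem we can thin out the lists, keeping them arbitrarily long, so that the following hold. All connections are pairwise apart. Those in one list have the same shape, and their final cutters, if any, have the same colour. The values of $M$ between corresponding points of two connections, and the relative order of their tubes, depend only on their lists and on their order within a list.

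Let $W$ be a window that is cut by the final cutters of neither list. The copies of $W$ in the starting and final tubes of a connection are its two {\it ports}. Its {\it route} runs from the far end of one port to the far end of the other. It follows $P$, except that from a final cutter it steps to a point of the final tube that witnesses the cutting, and then follows that tube. A port is {\it upper} if the rest of the route is attached to its last point, and {\it lower} otherwise.

By Lemma~\ref{lem:real}(1), all routes can be realized in $G$ with any prescribed adjacencies on their steps along $P$. The adjacency on a step from a cutter can also be prescribed, by the choice of the final tube. If the chosen final tube is the starting tube itself, we realize a second copy of it by Lemma~\ref{lem:real}(2). By Lemma~\ref{lem:chart}(3), this copy can be made to behave as a tube immediately before or immediately after the first copy, and we put it on the side of the cutter. The key property of these realizations is:
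\begin{quote}
$(**)$ A vertex outside the ports has the same adjacency to all vertices that occupy a given interior position in a port.
\end{quote}
For points outside $\ov U$ this follows from the choice of $O$. For points of $\ov U$ it follows from Lemma~\ref{lem:chart}(2), because those whose colour cuts $W$ lie on one side of all of $I$.

{\it Gluing.} If the connections of some list have one upper and one lower port, use only that list. Otherwise the forward connections have two upper ports, the backward connections have two lower ports, and we use both lists. In a list, the starting ports form a monotone sequence in the order of tubes, and so do the final ports. After discarding the first and last connections, there are two possibilities. Either one sequence lies wholly before the other, or they alternate, with the two ports of each connection next to each other.

Divide each list into consecutive {\it bundles}, to be read alternately forward and backward. Use two bundles if both ports are of the same kind and one sequence lies before the other, and four bundles otherwise. We can choose the directions so that the upper ports form four consecutive blocks in the order of tubes, which are read in increasing, decreasing, increasing and decreasing order. We do the same for the lower ports.

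Start at an upper port of the first block and traverse its route. Whenever we arrive at a port in block number $i$, take the next unused connection that has a port of the opposite kind in block number $i$. Identify the two ports and traverse the new route. If both ports of the new route are in this block, enter by the one that comes first in the direction of the block. Stop after many routes and delete the two unmatched ports. The identification preserves the order of the ports.

Define a graph $H$ on the resulting sequence of vertices. Adjacency between vertices outside the ports is inherited from $G$. Towards these vertices, the last vertex of a port behaves as its upper copy, and the other vertices of the port behave as their lower copies. Adjacency between different ports is given by $\Delta$ and their order. Within a port we prescribe the same adjacencies in both copies.

Colour a vertex of $H$ by its position in its route or routes, their bundles, and their directions of traversal. The number of colours is bounded. Choose the final tubes according to the bundle and direction only. Then, for vertices at least three routes apart, adjacency is a function $D$ of the colours of the earlier and the later vertex. This function does not depend on the adjacencies prescribed along $P$. Its value at the colours of a step to or from a cutter does not depend on the choice of the final tube. We can therefore make every two consecutive vertices disagree with $D$. With the predictions given by $D$, the first vertex of $H$ reaches the last, and each arc advances by a bounded number of routes. So we obtain arbitrarily long shortest directed paths.

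It remains to check that $H\in\X$. Take $k$ of its vertices. One of the $k+1$ interior positions of $W$ is occupied by none of them. Map port vertices after this position to their upper copies, and those before it to their lower copies. Adjacency to vertices outside the ports is preserved by $(**)$. Adjacency between port vertices on the same side of this position is preserved because the order of the ports is. Between the two sides it is given by a symmetric value of $\Delta$, so it is preserved too. Thus the $k$ vertices embed in $G$, and $H\in\X$. This contradicts chain-freeness.
\end{proof}

\subsection{Geodesics with anchored beginnings}

An {\it atlas} is a finite family of triples $(z,U_z,O_z)$ as in Lemma~\ref{lem:rare}. A point is {\it free} if it lies in some $O_z$ and is unanchored in $U_z$.

Let $x\in Z$ and $\Lambda>\ell$. A {\it pocket} of $(x,\Lambda)$ is a component of $Z\setminus B_{\ell-1}(x)$ contained in $B_{\Lambda-1}(x)$. An {\it excursion} is a walk in a pocket whose ends $y,y'$ are at distance $\ell$ from $x$. By Lemma~\ref{lem:tree}, $y'\in B_k(y)$. The excursion is {\it tight} if, for every chart $U$ of $B_r(y)$, every walk in $Z$ that is termwise close enough to the excursion has its ends joined in $U$.

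\begin{lem}\label{lem:good}
For every atlas, every non-empty open $V\subseteq Z$ and every $n>\ell$, there are $x\in V$ and $\Lambda\ge n$ such that
\begin{itemize}
\item[(a)] $x$ starts a geodesic of length $\Lambda$, and no such geodesic has a free point in $B_\ell(x)$;
\item[(b)] all excursions of $(x,\Lambda)$ are tight.
\end{itemize}
\end{lem}

\begin{proof}
We work in the component of the point $o$ of Lemma~\ref{lem:Z}. The {\it level} of a point is its distance from $o$, and a {\it $t$-branch} is a component of the set of points of level at least $t$. Let $g$ be such that every geodesic of length $g$ meets $V$. We may assume $n\ge10(\ell+g)$.

\begin{claim}
For every such $n$ there is $n'$ with the following property. If $\Gamma$ is a geodesic from $o$ of length at least $t+n'$, then there are a geodesic $\Gamma'$ from $o$ ending in the same $t$-branch, a point $x\in V$ on $\Gamma'$ of level at least $t+2\ell$, and $\Lambda\in[n,n']$, such that {\rm(a)} holds and $\Gamma'$ continues for at least $\Lambda$ steps after $x$.
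\end{claim}

\begin{proof}
Let $N$ be large, $\Lambda_i=4^{N-i}n$ and $n'=2\Lambda_0$. Start with $\Gamma_0=\Gamma$ and $t_0=t$. Given a geodesic $\Gamma_i$ from $o$ of length at least $t_i+2\Lambda_i$, choose $x\in V$ on it with level between $t_i+2\ell$ and $t_i+2\ell+g$. If (a) holds for $(x,\Lambda_i)$, we are done.

Otherwise a geodesic of length $\Lambda_i$ from $x$ to some $x'$ has a free point $y\in B_\ell(x)$. By Lemma~\ref{lem:tree}(2), $y$ is within distance $k$ of a point $y_1$ on $\Gamma_i$ or on a geodesic from $o$ to $x'$. Let $\Gamma_{i+1}$ be the geodesic in question and $t_{i+1}$ the level of $y_1$. Since $y_1\in B_{\ell+k}(x)$, we have $t_i<t_{i+1}\le t_i+4\ell+g$, and $\Gamma_{i+1}$ ends in the same $t_i$-branch as $\Gamma_i$. It continues after $y_1$ for at least $\Lambda_i-\ell-k\ge2\Lambda_{i+1}$ steps.

If this happens $N$ times, then by Lemma~\ref{lem:tree}(1) the points of $\Gamma_N$ at levels $t_1,\ldots,t_N$ are within distance $2k$ of free points. For large $N$ this contradicts Lemma~\ref{lem:rare}.
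\end{proof}

Apply the claim twice. The first time, take $n$ very large and $t=n'$, and obtain $(x_1,\Lambda_1)$. The second time, use the resulting geodesic with $t$ equal to the level of $x_1$ plus $2\ell$, and obtain $(x_2,\Lambda_2)$. Let $B$ be the $t$-branch containing $x_2$. It is connected, avoids $B_\ell(x_1)$ and has a point at distance at least $\Lambda_1$ from $x_1$. So it meets no pocket of $x_1$. Its complement is connected, avoids $B_\ell(x_2)$ and contains $o$, which is at distance at least $\Lambda_2$ from $x_2$. So the complement meets no pocket of $x_2$. Hence the pockets of $x_1$ are disjoint from those of $x_2$.

Let $E$ be an excursion from $y$ to $y'$ that is not tight, as witnessed by $U$. We may assume that $U$ is part of a chart of $B_r(y)\cup E$. Take a walk close to $E$ whose ends are not joined in $U$. By Lemma~\ref{lem:chart}(4), this walk or its reverse has a lift whose first vertex does not reach its last vertex in $U$. A shortest directed path between these vertices within the lift must therefore leave $U$. In the limit we get a run in $E$ with ends $y,y'$ and a term outside $B_r(y)$. A block of $k$ consecutive terms containing this term is at distance greater than $r-k$ from $y$.

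If both $x_1$ and $x_2$ violate (b), we obtain two such runs in disjoint pockets. Join their ends by geodesics. By Lemma~\ref{lem:tree}(1), the points of a pocket that have links leaving it are pairwise within distance $k$. So these geodesics meet the pocket of $y$ only within distance $2k$ of $y$. Each block is therefore apart from both geodesics and from the other run, contrary to Lemma~\ref{lem:hair}.
\end{proof}

\subsection{Construction of a convergent sequence of paths}

\begin{lem}\label{lem:tower}
The class $\X$ does not contain arbitrarily large patterns.
\end{lem}

\begin{proof}
We derive a contradiction from the assumption of this section. Let $F_0\subseteq F_1\subseteq\cdots$ be finite sets exhausting $V(G)$. Start with any $x_0\in V_{-1}=Z_4$. Stage $j$ produces an atlas, a point $x_{j+1}$ and a number $\Lambda_{j+1}$ given by Lemma~\ref{lem:good} for this atlas, and a clopen set $V_j$ with $x_{j+1}\in V_j\subseteq V_{j-1}$.

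{\it Candidates.} At stage $j$, fix a chart of $S_j=B_R(x_j)$. All charts of this stage are restrictions of it, and $\Delta_j$ denotes their function. For every finite partition of $V(G)$ and every $n$, choose an atlas with centres $z\in B_\ell(x_j)$, one of which is $x_j$. We require that the sets $O_z$ cover $B_\ell(x_j)$, that each lies inside or outside $Z_5$, and that $U_z$ meets only parts of the partition that belong to points of $B_r(z)$. Lemma~\ref{lem:good} gives a {\it candidate} $x\in O_{x_j}$, containing the same part as $x_j$ and with $B_\ell(x)$ covered by the sets $O_z$, together with a geodesic of length at least $n$ from $x$.

As the partition is refined and $n$ grows, these geodesics have a cluster point $\omega_0,\omega_1,\ldots$, which is an infinite walk from $x_j$. It meets every non-empty clopen subset of $Z$, so it lies in no ball.

{\it The target.} Suppose $j\ge1$. Let $\omega_s$ be the first term at distance $\ell$ from $x_j$ that is not in a pocket of $(x_j,\Lambda_j)$. Its component of $Z\setminus B_{\ell-1}(x_j)$ has a point at distance $\Lambda_j$ from $x_j$. A geodesic to this point meets $Z_5$ in some $y\in B_{\ell/2}(x_j)$. By (a), $y$ is anchored in a column $K_{j-1}$ of a chart $U_z$ from the atlas of stage $j-1$, where $y\in O_z$ and $z\in Z_5$. By Lemma~\ref{lem:tree}(2), $y$ is within distance $k$ of some $\omega_t$ with $t<s$. Hence $K_{j-1}\in\omega_t$ by Lemma~\ref{lem:chart}(1). The walk $\omega_0,\ldots,\omega_t$ stays in $B_{\ell-1}(x_j)$ except for finitely many excursions, and these are tight by (b). For $j=0$ we omit everything that refers to this walk, and put $Y=\emptyset$ below.

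{\it The charts.} Let $T$ consist of $Z_5\cap B_\ell(x_j)$ and the first points of these excursions. It is closed and at distance at least $10r$ from $x_j$. Take charts $U_j,U_j^1,U_j^2$ of $S_j$, $B_r(x_j)$ and $B_{4r}(T)$ as in Lemma~\ref{lem:tie}. We make $U_j$ correct on $F_j$. By Lemma~\ref{lem:chart}(5) and (1), we may also assume that no point of $S_j$ is anchored in $U_j$.

For each colour $\beta$, take a walk in $S_j$ from a point of colour $\beta$ to $\omega_t$. Lift it from a vertex $v_\beta$ into $K_{j-1}$, keeping at each step both a neighbour and a non-neighbour. Let $Y\subseteq U_j$ be the finite set of all these vertices. Then $v_\beta$ reaches $K_{j-1}$ inside $Y$ for any predictions that are constant on the colour classes of $Y$.

Choose a chart $U_j^0\subseteq U_j^2$ of $B_r(T)$, correct on $Y$, such that every $x$ close enough to $x_j$ satisfies the following conditions.
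\begin{itemize}
\item[(i)] Every $a\in B_R(x)$ lies in $\ov{U_j}$, and $\tau_a(v)=\Delta_j(a,v)$ for $v\in Y$.
\item[(ii)] For every $a\in B_R(x)$, either $\tau_a(v)=\Delta_j(a,v)$ for all $v\in U_j^0$, or $B_{2r}(a)\subseteq\ov{U_j^2}$.
\end{itemize}
Condition (ii) can be achieved by compactness. Its second alternative holds on an open set containing $B_{2r}(T)$, and the rest of $S_j$ is apart from $B_r(T)$.

{\it The choice.} Let $x_{j+1}$ be a candidate with a very fine partition, whose geodesic is very close to $\omega$ up to time $t$. Then its atlas has $U_{x_j}\subseteq U_j^1$, and $U_z\subseteq U_j^0$ for $z\in Z_5$. The point of its geodesic at time $t$ contains $K_{j-1}$. For each excursion, with first point $y$, the corresponding stretch of the geodesic has its ends joined in a chart of $B_r(y)$ inside $U_j^0$. If they are anchored in a common column of this chart, we {\it mark} that column. The other points of the geodesic up to time $t$ lie in $\ov{U_j}$. We also mark $K_j$, which is determined at the next stage. Thus stage $j$ has finitely many marked columns. Each is a column of a chart of some $B_r(z)$, $z\in T$, inside $U_j^0$, and we call $z$ its centre. Let $E_j$ be the union of the columns of $U_j^2$ that contain them.

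Since $x_{j+1}$ is not free, it is anchored in $U_j^1$. As it can be taken arbitrarily close to $x_j$, we can choose $V_j$ so that every $x\in V_j$ satisfies (i), (ii) and
\begin{itemize}
\item[(iii)] $x$ is anchored in $U_j^1$, and every walk of length at most $R$ from $x$ has a shadow from $x_j$, with respect to the colours of all stages $i\le j$ and to the sets $E_i$ with $i<j$.
\end{itemize}
This completes the construction.

\begin{claim}\label{cl:block}
If $p\in\bigcap_jV_j$ and $a\in B_R(p)$, then $E_j\in a$ for only finitely many $j$.
\end{claim}

\begin{proof}
Let $w$ be a walk of length at most $R$ from $p$ to $a$, and let $\Delta_j(w)$ be the matrix of values of $\Delta_j$ on its terms. Suppose that $E_j\in a$ and $i>j$. The shadow $w'$ of $w$ from $x_i$ starts at a point anchored in $U_j^1$ and ends at a point anchored in $U_j^2$. It lies in $S_i\subseteq\ov{U_j}$. By Lemma~\ref{lem:tie},
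$$\Delta_i(w)=\Delta_i(w')=M(w')\ne\Delta_j(w')=\Delta_j(w).$$
There are only finitely many possible matrices.
\end{proof}

{\it The final predictions.} Let $p$ be a cluster point of the $x_j$. The traces in $B_R(p)$, finite in number by Lemma~\ref{lem:fin}, are the {\it final predictions}. For a finite set $F\subseteq F_j$ and $i>j$, every trace in $S_i$ agrees on $F$ with a trace in $S_j$, because $S_i\subseteq\ov{U_j}$. So the sets of restrictions to $F$ eventually stabilize, and by compactness the remaining restrictions all occur in $B_R(p)$. Hence for large $j$ we can assign a final prediction to every colour of $U_j$ in such a way that, for each finite $F$, all but finitely many $U_j$ are correct on $F$. {\it For the rest of the proof, arcs are defined by the final predictions}, while columns keep their meaning.

For a marked column with centre $z$, let $\Theta$ be the set of final predictions assigned to the colours of $B_r(z)$. For each $\Theta$ that occurs at infinitely many stages, take a cluster point $(p_\Theta,z_\Theta)$ of the corresponding pairs $(x_j,z)$. Then $p_\Theta\in\bigcap_jV_j$ and $z_\Theta\in B_\ell(p_\Theta)$, and every member of $\Theta$ is the trace of a point of $B_r(z_\Theta)$. Discard finitely many stages so that only these sets $\Theta$ occur and, by Claim~\ref{cl:block}, no $z_\Theta$ contains any $E_j$.

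Fix a remaining stage $j$. Let $Q$ be the union of the finitely many columns of $U_j$ that contain a marked column or belong to some $p_\Theta$. For each colour $\beta$, take $q\in S_j$ of that colour. It is unanchored in $U_j$, so it is linked to no point of $\ov Q$. By compactness, $q$-almost every $v$ satisfies $e(u,v)=\Delta_j(\beta,u)$ for all $u\in Q$. Choose such a vertex $v'_\beta$ that also starts a lift, ending in $K_{j-1}$, of a walk in $S_j$ from $q$ to $\omega_t$. By (i), each $v_\beta$ also reaches $K_{j-1}$ inside $U_j$. Call the vertices $v_\beta$ and $v'_\beta$ {\it exits}.

\begin{claim}\label{cl:switch}
Every vertex of a marked column $K$ of stage $j$ reaches, inside $U_j$, either an exit or all of $K$.
\end{claim}

\begin{proof}
Let $\Theta$ correspond to $K$, and put $B=B_r(z_\Theta)$. Then $B\subseteq\ov Q$ by (i) and Lemma~\ref{lem:chart}(1). We first show that one of the following holds:
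\begin{itemize}
\item[(1)] $\tau_a(v)=\Delta_j(a,v)$ for all $a\in B$ and $v\in K$;
\item[(2)] $\tau_a(v)=\Delta_j(v,a)$ for all $a\in B$ and $v\in K$.
\end{itemize}
If (1) fails, then $B\subseteq\ov{U_j^2}$ by (ii). The points of $B$ are then equivalent in $U_j^2$, and they do not contain the column of $U_j^2$ that includes $K$. So they all lie before this column or all lie after it, which gives (1) or (2).

Let $u\in K$ have no arc to an exit, and let its final prediction be $\tau_a$ with $a\in B$. The absence of arcs to $v_\beta$ and $v'_\beta$ gives $\Delta_j(a,\beta)=\Delta_j(u,\beta)$ and $\Delta_j(\beta,a)=\Delta_j(\beta,u)$ for all $\beta$. So in case (1) the arcs from $u$ inside $K$ are those of the original chart. In case (2) they are the reversals of the original arcs into $u$. The column $K$ is strongly connected under both orientations, and the claim follows.
\end{proof}

The column $K_j$ belongs to a point of $B_\ell(x_{j+1})$. Walk from this point to $x_{j+1}$ inside this ball, and then along the chosen geodesic up to time $t$. Replace each stretch that corresponds to an excursion by a walk in $\ov{U_j^0}$ or by a jump inside its marked column. We obtain finitely many walks in $\ov{U_j}$, each leading from a marked column to the next one, and the last leading to $K_{j-1}$. Fix a lift of each of them between these columns, and fix a directed path from each exit to $K_{j-1}$. By Claim~\ref{cl:switch}, there is a finite set $W_{j-1}\subseteq K_{j-1}$ that every vertex of $K_j$ reaches inside $U_j$. In particular, every vertex of $W_j$ does. This holds for all large $j$ and contradicts Lemma~\ref{lem:conv}.
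\end{proof}

Combining Lemma~\ref{lem:tower} with Lemma~\ref{lem:pat}, we obtain the structural result on which the rest of the paper depends.

\begin{thm}\label{thm:core}
Every finitely defined chain-free class of graphs has bounded clique-width.
\end{thm}

\section{Well-quasi-ordered finitely defined classes}\label{sec:wqo}

A {\it periodic chain} is an infinite chain $x_1,x_2,\ldots$ whose sequence of colours is periodic.

\begin{lem}\label{lem:periodic}
A finitely defined class that is not chain-free contains a periodic chain.
\end{lem}

\begin{proof}
Fix $m$ and $\Delta$ for which the class has arbitrarily long chains. Whether a chain contains a given graph is determined by which short factors occur in its colour word, in order and with gaps between them. So the colour words of chains in the class form an infinite regular language closed under taking factors. By the pumping lemma, it contains all powers of some non-empty word.
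\end{proof}

\subsection{Finitely defined wqo classes have bounded clique-width}

A wqo class may contain a periodic chain. We show that the other vertices must then see long stretches of the chain periodically. The proof needs a rigidity property of chains.

\begin{lem}\label{lem:rigid}
Let the vertices of $H$ have $m'$ colours and integer positions $\pi(v)$. Call a pair of vertices {\rm special} if their positions are equal, or if their positions are consecutive and each vertex is alone at its position. Suppose that, for non-special pairs with $\pi(u)<\pi(v)$, the value $e(u,v)$ depends only on the colours of $u$ and $v$. Then in every $m$-chain of $H$ the number of non-special consecutive pairs is bounded in terms of $m$ and $m'$.
\end{lem}

\begin{proof}
Call a non-special pair $(x_i,x_{i+1})$ a {\it rise} or a {\it fall} according to the change in position. Its type records both colours of both vertices. Let $i<j$ be rises of the same type. Since $e(x_i,x_{j+1})\ne e(x_i,x_{i+1})$, either $\pi(x_{j+1})\le\pi(x_i)$, or $x_{j+1}$ is alone at position $\pi(x_i)+1$. In particular $\pi(x_{j+1})<\pi(x_{i+1})$. Symmetrically, falls $a<b$ of the same type satisfy $\pi(x_{b+1})\ge\pi(x_a)-1$.

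Between two successive rises $i<j$ of one type, the chain passes from above $h=\pi(x_{j+1})$ to below $h$. So some intermediate step has $\pi(x_a)>h\ge\pi(x_{a+1})$. This step is not special, because $x_{j+1}$ occupies position $h$. For successive pairs of rises the values $h$ strictly decrease, so the falls obtained have distinct types. This bounds the number of rises, and the number of falls is bounded symmetrically.
\end{proof}

Fix a periodic chain in a finitely defined wqo class $\Y$, and let $L_N$ be the graph on its first $N$ vertices. Let $p$ be a multiple of its period. Given a copy of $L_N$ in a graph, a {\it defect} is a pair $(v,i)$ such that $v$ lies outside the copy and $e(v,x_i)\ne e(v,x_{i+p})$.

\begin{lem}\label{lem:defect}
We can choose $p$ so that for every $n$ there is $N$ with the following property: every copy of $L_N$ in a graph of $\Y$ has $n$ consecutive indices with no defect.
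\end{lem}

\begin{proof}
Fix $p$ and a number $s$. A graph consisting of some $L_N$ and some extra vertices is {\it $(t,n)$-marked} if it satisfies the following conditions. The chain has $t$ intervals, called zones, separated by at least $n$ vertices. For every defect, $x_i$ and $x_{i+p}$ lie in a zone, and each zone has between $1$ and $s$ defects. Moreover, one of the following holds:
\begin{itemize}
\item there is just one extra vertex;
\item there is one extra vertex for each zone, with all its defects in that zone; the extra vertices form a clique or an independent set; and the adjacency between an extra vertex and a vertex $x_i$ outside its zone depends only on $i\bmod p$ and on the side of the zone on which $x_i$ lies.
\end{itemize}

\begin{claim}\label{cl:marked}
For all $p,s$ there is $t$ such that $\Y$ does not contain $(t,n)$-marked graphs for all $n$.
\end{claim}

\begin{proof}
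Otherwise, as $\Y$ is wqo, some $(t,n)$-marked graph $H$ embeds in a $(t,n')$-marked graph $H'$ with $n'>|V(H)|$. The image misses a vertex between any two zones. Cutting there divides it into pieces, each associated with one zone and its extra vertex. If there is only one extra vertex, we set it aside instead. Adjacency between different pieces is determined by their order and by $p+1$ colours.

Below, all bounds are independent of $t$. By Lemma~\ref{lem:rigid}, with the pieces at even positions, the chain of $H$ meets boundedly many pieces. So it uses boundedly many extra vertices of $H'$. Remove these and apply the lemma again, with the indices of the chain of $H'$ as positions. The chain of $H$ falls into boundedly many intervals, each mapped in order or in reverse order onto an interval of the chain of $H'$.

Consider a defect $(v,i)$ of $H$ with $x_{i-1},\ldots,x_{i+p+1}$ in one of these intervals. By periodicity, the image of $v$ is not in the chain of $H'$. So this defect is mapped to a defect in one of boundedly many pieces. The remaining defects of $H$ lie near the ends of the intervals, and hence in boundedly many zones. Thus $t$ is bounded.
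\end{proof}

Let $p_0$ be the period of the chain. Write the neighbourhood of one extra vertex in $L_{Np_0}$ as a word over $\{0,1\}^{p_0}$. As in Lemma~\ref{lem:periodic}, the words giving graphs of $\Y$ form a regular language closed under taking factors. Take an automaton for it in which every state lies on an accepting path. Suppose that some state has two loops labelled by words $u,w$ with $uw\ne wu$. Then $uwu$ does not have period $|u|$, and the words $(u^nw)^tu^n$ contradict Claim~\ref{cl:marked} with $p=|u|p_0$. So the loops at each state are labelled by powers of one word. Taking a common multiple of their lengths, we get $p$ and $s$ such that every outside vertex has at most $s$ defects.

Suppose that the lemma fails for this $p$. Then there are copies with arbitrarily many defects $(v_1,i_1),(v_2,i_2),\ldots$, where the $v_a$ are distinct and the indices $i_1<i_2<\cdots$ are arbitrarily far apart. Colour each triple $a<b<c$ according to whether $v_a$ has a defect in $[i_b,i_c]$ and whether $v_c$ has a defect in $[i_a,i_b]$. In a large monochromatic set both answers are no, because each vertex has at most $s$ defects. Renumber this set and trim the chain at both ends, so that the defects of $v_a$ lie between $i_{a-1}$ and $i_{a+1}$. Keep every third $v_a$. By Ramsey's theorem, many of them form a clique or an independent set and have the same periodic neighbourhoods on the left and on the right. This gives $(t,n)$-marked graphs for all $t$ and $n$, contrary to Claim~\ref{cl:marked}.
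\end{proof}

The last ingredient allows us to shorten a stretch without defects.

\begin{lem}\label{lem:replace}
Let $\Y$ be finitely defined. For every $b$ there is $n$ with the following property. If $H\in\Y$ has the fewest vertices among the graphs of $\Y$ with a well-linked set $W$ of a given size, then every set $A$ of cut-rank at most $b$ with $|A\cap W|\le b$ has fewer than $n$ vertices.
\end{lem}

\begin{proof}
Write $e(a,v)=\langle\lambda(a),\mu(v)\rangle$ for $a\in A$ and $v\notin A$, with vectors in $\mathbb F_2^b$. A cut of $H$ divides $A$ into $A_1,A_2$, and its matrix has the form
$$\begin{pmatrix}X&\lambda_1\mu_2^{\top}\\ \mu_1\lambda_2^{\top}&Y\end{pmatrix}.$$
Bring $X$ to diagonal form and clear the rows and columns of its non-zero entries. The rank of the cut becomes
$$\operatorname{rk}X+\operatorname{rk}\begin{pmatrix}0&C_1\mu_2^{\top}\\ \mu_1C_2&Y+\mu_1C_3\mu_2^{\top}\end{pmatrix},$$
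where $C_1,C_2,C_3$ can be taken to be $b\times b$ matrices that depend only on $H[A]$, $\lambda$ and $A_1$.

Let the forbidden graphs of $\Y$ have at most $k$ vertices. The {\it signature} of $(H[A],\lambda,A\cap W)$ consists of the number $|A\cap W|$, the set of $\lambda$-labelled induced subgraphs with at most $k$ vertices, and the set of tuples $(\operatorname{rk}X,C_1,C_2,C_3,|A_1\cap W|)$ over the partitions with $\operatorname{rk}X<3b$. There are finitely many signatures. Replace $A$ by a smallest labelled graph with the same signature. The new graph has the same induced subgraphs with at most $k$ vertices, so it is in $\Y$.

The new set $W$ is well-linked. Indeed, a cut with $\operatorname{rk}X<3b$ has the same rank, and divides $W$ into parts of the same sizes, as some cut of $H$. A cut with $\operatorname{rk}X\ge3b$ has rank at least $\operatorname{rk}Y+2b$. Compare it with the cut of $H$ that has all of $A$ on one side and agrees with it elsewhere. That cut has rank at most $\operatorname{rk}Y+b$, and the sizes of its parts of $W$ differ by at most $b$. So the required inequality holds again. By the choice of $H$, the set $A$ was already a smallest representative of its signature.
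\end{proof}

We now have everything needed to prove the conjecture of Lozin, Razgon and Zamaraev.

\begin{thm}\label{thm:main}
Every finitely defined class of graphs that is well-quasi-ordered by the induced subgraph relation has bounded clique-width.
\end{thm}

\begin{proof}
Suppose not. A wqo class has no infinite decreasing sequence of hereditary subclasses, so it has a minimal hereditary subclass $\Y$ of unbounded clique-width. This subclass is obtained by forbidding an antichain of further graphs, so it is finitely defined too. By Theorem~\ref{thm:core} and Lemma~\ref{lem:periodic}, $\Y$ contains a periodic chain. Take $p$ from Lemma~\ref{lem:defect}, put $b=p+2$, and take $n$ from Lemma~\ref{lem:replace}. Choose $N$ so that every copy of $L_N$ has $2n$ consecutive indices with no defect.

By minimality, the $L_N$-free graphs of $\Y$ have bounded clique-width. So a smallest graph $H\in\Y$ with a well-linked set $W$ of a large enough given size contains $L_N$. Take two disjoint intervals of $n$ vertices in its stretch without defects. In each of them, apart from its two ends, vertices with congruent indices modulo $p$ have the same neighbours outside the interval. So both have cut-rank at most $b$. Each therefore contains at most $b$ vertices of $W$ or all but at most $b$ of them, and one of the two contains at most $b$. This contradicts Lemma~\ref{lem:replace}.
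\end{proof}

\subsection{Labelled well-quasi-orderability is decidable}

We use the following result.

\begin{thm}[Dumas and Lopez \cite{DL}]\label{thm:DL}
Given a monadic second-order interpretation from finite trees to graphs, it is decidable whether its image is labelled wqo.
\end{thm}

Theorem~\ref{thm:core} removes the need to know a bound on the clique-width in advance.

\begin{thm}\label{thm:dec}
There is an algorithm that, given a finite set $\mathcal F$ of graphs, decides whether the class of $\mathcal F$-free graphs is labelled well-quasi-ordered.
\end{thm}

\begin{proof}
We run two procedures in parallel. The first enumerates the periodic chains and tests whether each is $\mathcal F$-free. By periodicity, it suffices to inspect an initial part of computable length. If one is found, the answer is no. Indeed, label each vertex of $L_N$ by its colour and by whether it is first or last, making distinct labels incomparable. A label-preserving embedding preserves the arcs defined by $\Delta$, so it cannot increase the distance from the first vertex to the last. These labelled graphs therefore form an infinite antichain.

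The second procedure tests, for $w=1,2,\ldots$, whether some $\mathcal F$-free graph has rank-width exactly $w+1$. This is decidable. Such graphs have clique-width less than $2^{w+2}$ \cite{OS}. The condition is effectively expressible in monadic second-order logic with parity, and satisfiability in this logic is decidable over graphs of bounded clique-width \cite{CO}. If there is no such graph, then the class has rank-width at most $w$, since deleting a vertex lowers rank-width by at most one. The class is then the image of an interpretation that we can compute: it evaluates those clique-width expressions of the resulting width whose value is $\mathcal F$-free. Theorem~\ref{thm:DL} gives the answer.

By Theorem~\ref{thm:core} and Lemma~\ref{lem:periodic}, at least one of the two procedures terminates.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ALR} A. Atminas, V. Lozin and I. Razgon, Graphs without large bicliques and well-quasi-orderability by the induced subgraph relation, arXiv:1410.3260.
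\bibitem{BL} S. Braunfeld and M. C. Laskowski, Characterizations of monadic NIP, {\it Trans. Amer. Math. Soc. Ser. B} 8 (2021) 948--970.
\bibitem{BC} R. Brignall and D. Cocks, A framework for minimal hereditary classes of graphs of unbounded clique-width, {\it SIAM J. Discrete Math.} 37 (2023) 2558--2584.
\bibitem{BEV} R. Brignall, M. Engen and V. Vatter, A counterexample regarding labelled well-quasi-ordering, {\it Graphs Combin.} 34 (2018) 1395--1409.
\bibitem{CD} V. Chepoi and F. Dragan, A note on distance approximating trees in graphs, {\it European J. Combin.} 21 (2000) 761--766.
\bibitem{CKOS} M. Chudnovsky, R. Kim, S. Oum and P. Seymour, Unavoidable induced subgraphs in large graphs with no homogeneous sets, {\it J. Combin. Theory Ser. B} 118 (2016) 1--12.
\bibitem{CO} B. Courcelle and S. Oum, Vertex-minors, monadic second-order logic, and a conjecture by Seese, {\it J. Combin. Theory Ser. B} 97 (2007) 91--126.
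\bibitem{DLP1} K. K. Dabrowski, V. V. Lozin and D. Paulusma, Well-quasi-ordering versus clique-width: new results on bigenic classes, {\it Order} 35 (2018) 253--274.
\bibitem{DLP2} K. K. Dabrowski, V. V. Lozin and D. Paulusma, Clique-width and well-quasi-ordering of triangle-free graph classes, arXiv:1711.08837.
\bibitem{DRT} J. Daligault, M. Rao and S. Thomass\'e, Well-quasi-order of relabel functions, {\it Order} 27 (2010) 301--315.
\bibitem{Dam} P. Damaschke, Induced subgraphs and well-quasi-ordering, {\it J. Graph Theory} 14 (1990) 427--435.
\bibitem{Ding} G. Ding, Subgraphs and well-quasi-ordering, {\it J. Graph Theory} 16 (1992) 489--502.
\bibitem{DL} M. Dumas and A. Lopez, Well-quasi-ordered classes of bounded clique-width, {\it Proc. LICS 2026}, 38:1--38:24; arXiv:2601.18571.
\bibitem{DMT} J. Duron, N. M\"ahlmann and S. Toru\'nczyk, Hereditary 2-WQO graph classes have bounded clique-width, arXiv:2607.10939.
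\bibitem{Gya} A. Gy\'arf\'as, Problems from the world surrounding perfect graphs, {\it Zastos. Mat.} 19 (1987) 413--441.
\bibitem{KL} N. Korpelainen and V. V. Lozin, Bipartite induced subgraphs and well-quasi-ordering, {\it J. Graph Theory} 67 (2011) 235--249.
\bibitem{LRZ} V. Lozin, I. Razgon and V. Zamaraev, Well-quasi-ordering versus clique-width, {\it J. Combin. Theory Ser. B} 130 (2018) 1--18.
\bibitem{OS} S. Oum and P. Seymour, Approximating clique-width and branch-width, {\it J. Combin. Theory Ser. B} 96 (2006) 514--528.
\bibitem{Pet} M. Petkov\v sek, Letter graphs and well-quasi-order by induced subgraphs, {\it Discrete Math.} 244 (2002) 375--388.
\bibitem{Pou} M. Pouzet, Un bel ordre d'abritement et ses rapports avec les bornes d'une multirelation, {\it C. R. Acad. Sci. Paris S\'er. A} 274 (1972) 1677--1680.
\end{thebibliography}

\end{document}
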